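\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Sat}{\mathrm{Sat}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}

\title{Monadic Simultaneous Rigid $E$-Unification Is Decidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that \emph{simultaneous rigid $E$-unification} is decidable when all function symbols have arity at most one. This answers a question left open in the 1990s by Degtyarev, Gurevich, Matiyasevich and Voronkov. The algorithm also accepts constraints given by automata whose transitions are labelled by variables. In particular, word equations remain decidable together with any number of constraints ``$U$ is not a factor of $V$''. The proof compresses solutions inside a well quasi ordered family of systems, accelerates one-counter cycles with divisibility formulae, and saturates backwards.
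\end{abstract}

\section{Introduction}

\textbf{Context:}
A \emph{rigid equation} has the form $s_1=t_1,\dots,s_k=t_k\vdash s=t$, with first order terms. A ground substitution solves it if the instantiated hypotheses imply the instantiated conclusion. Simultaneous rigid $E$-unification (SREU) asks for a common solution of finitely many rigid equations. It comes from proof search with equality \cite{GRS}, and it is undecidable \cite{DV}.

The \emph{monadic} case has only constants and unary function symbols. Degtyarev, Matiyasevich and Voronkov \cite{DMV} showed that it contains word equations, and they decided it for a single unary symbol. Gurevich and Voronkov \cite{GV} decided it when there is one variable or when the hypotheses are ground; see also \cite{CGJV}. To our knowledge, the full monadic case has been open since then.

\medskip\noindent
\textbf{Word equations:}
Word equations are decidable \cite{Mak}, and Je\.z's recompression method gives a short proof \cite{Jez} that extends to regular constraints \cite{DJP}. Many other extensions are undecidable \cite{DGHMN}, and length constraints have just been added to that list \cite{Len}. For the negated factor relation, Havlena, He\v{c}ko, Hol\'ik and Leng\'al \cite{HHHL} decide one such constraint together with regular constraints and a restricted class of equations, called chain-free.

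\medskip\noindent
\textbf{Our contributions:}
We decide conjunctions of word equations, monadic rigid equations, and membership constraints for automata with variables on their transitions (Theorem~\ref{thm:main}). A membership constraint may be negated if no variable lies on a cycle of its automaton. Without this restriction the problem is undecidable. In the table, D means decidable and U undecidable, and the bold entries are proved here.

\begin{center}
\begin{tabular}{|l|l|}\hline
SREU & U \cite{DV}\\\hline
Monadic SREU, one unary symbol & D \cite{DMV}\\\hline
Monadic SREU, one variable or ground hypotheses & D \cite{GV}\\\hline
Monadic SREU & \textbf{D} [Corollary \ref{cor:sreu}]\\\hline
Word equations and negated factor constraints & \textbf{D} [Corollary \ref{cor:factor}]\\\hline
Word equations and constraints such as $X\in\{Y,Z\}^*$ & \textbf{D} [Theorem \ref{thm:main}]\\\hline
Word equations and constraints $X\in Y^*$, $X\notin Y^*Z^*$ & \textbf{U} [Proposition \ref{prop:undec}]\\\hline
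\end{tabular}
\end{center}

Our plan resembles the way Finkel and Gupta \cite{FG} compute predecessors in one-counter affine systems: describe the iteration of each simple cycle by an arithmetic formula, then enlarge a set of predecessors until it is stable. Here the counter is the exponent of a letter. The effect of a cycle is itself unknown, so congruences become divisibility conditions, as in \cite{DMV,HKOW,LM}. The saturation stops by the usual argument for well structured transition systems \cite{ACJT,FS}.

Compressing a solution after detaching the ends of its variables is Je\.z's idea. Two things have to be added to it. First, a transition of an automaton can be used in unboundedly many contexts, and the states created next to it must still be removed. Second, a rigid equation may hold only because of an arbitrarily long Euclid-like computation on words. We show that a bounded part of this computation suffices at each stage.

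\medskip\noindent
\textbf{Outline:}
Section~\ref{sec:defs} translates constraints into systems of tests and orders these systems. Section~\ref{sec:accel} treats solutions in which only one letter occurs often. Section~\ref{sec:comp} constructs the compression. Section~\ref{sec:dec} gives the algorithm and its consequences.

\section{Rigid equations and systems of tests}\label{sec:defs}

\subsection{Rigid equations}

Let $A$ be an alphabet and $V$ a finite set of vertices. A \emph{term} is a pair $p\cdot w$ with $p\in V$ and $w\in A^*$, and we write $p$ for $p\cdot\varepsilon$. For a set $E$ of equations between terms, $\equiv_E$ is the least equivalence that contains $E$ and is stable under appending a letter. If vertices are read as constants and letters as unary function symbols, $\equiv_E$ is equational consequence.

An \emph{arc} $(p,w,q)$ stands for the equation $p\cdot w=q$. For a set $\Gamma$ of arcs, $\Gamma\vdash(p,w,q)$ means $p\cdot w\equiv_\Gamma q$. Two facts follow directly from the definition.
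\begin{itemize}
\item[(F1)] If $\Gamma\vdash(p,w,q)$, then $\Gamma\vdash(q,w',q')$ iff $\Gamma\vdash(p,ww',q')$.
\item[(F2)] Let $\iota$ map vertices to terms, possibly over other vertices and letters, and let $h$ be a morphism of words. If $\iota(p)h(w)\equiv_E\iota(q)$ for all arcs $(p,w,q)$ of $\Gamma$, then the same holds for all arcs entailed by $\Gamma$.
\end{itemize}

A \emph{graph} $G$ has finitely many vertices, edges labelled by letters, and finitely many edges labelled by variables. An assignment $\sigma$ of words to variables turns it into a set of arcs $\sigma G$. An \emph{automaton} $(G,I,F)$ accepts, under $\sigma$, the labels of the paths of $\sigma G$ from $I$ to $F$. It is \emph{restricted} if no variable edge lies on a cycle.

\begin{definition}
A \emph{constraint} over a finite alphabet $A$ is a finite conjunction of conditions of the following kinds, where $U,W,U_i,W_i$ are words of letters and variables, and variables range over $A^*$:
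\begin{itemize}
\item word equations $U=W$;
\item $U\in\mathcal A$ for an automaton $\mathcal A$, and $U\notin\mathcal A$ for a restricted automaton $\mathcal A$;
\item rigid equations $p_1\cdot U_1=q_1\cdot W_1,\dots,p_k\cdot U_k=q_k\cdot W_k\vdash p\cdot U=q\cdot W$.
\end{itemize}
\end{definition}

\begin{example}
Consider $p\cdot X=p,\ p\cdot Y=p\vdash p\cdot a=p$. The pair $(a^m,a^n)$ is a solution iff $\gcd(m,n)=1$. By (F1), $(x,y)$ is a solution iff $(xy,x)$ is one. So $(a,b),(ab,a),(aba,ab),\dots$ are solutions, and cancelling prefixes to verify them takes more and more steps.
\end{example}

We use a one-sided form of Stallings folding \cite{Sta}. Take a finite list of arcs with nonempty labels. If it contains $(p,y,q)$ and $(p,yx,q')$ with $x\neq\varepsilon$, a \emph{slide} replaces the second arc by $(q,x,q')$. If two of its entries are $(p,y,q)$ and $(p,y,q')$, a \emph{merge} deletes one of them and identifies $q$ with $q'$.

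\begin{lemma}\label{lem:fold}
Every sequence of slides and merges from $\Gamma$ is finite. A maximal one identifies two vertices $p,q$ iff $p\equiv_\Gamma q$.
\end{lemma}
\begin{proof}
The total length of the labels decreases. By (F1) and (F2), neither operation changes which vertices are equivalent. When neither applies, the rewriting $p\cdot yz\to q\cdot z$ along arcs $(p,y,q)$ is deterministic and terminating. Equivalent terms then have the same normal form, and every vertex is its own normal form.
\end{proof}

In particular, one can check whether a given assignment solves a rigid equation.

\subsection{Systems of tests}

In a system the alphabet is finite or countable, and variables take \emph{nonempty} values.

\begin{definition}
A \emph{system} has finitely many variables and finitely many \emph{tests}, on pairwise disjoint sets of vertices. There are three kinds of tests.
\begin{itemize}
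\item A \emph{positive test} $X\in(G,I,F)$.
\item A \emph{negative test} $X\notin(G,I,F)$, where the automaton is restricted.
\item A \emph{rigid test} $(C,T,H)$ of \emph{width} $r\ge1$. It consists of a graph $C$, a map $f$ from $\{1,\dots,r\}$ to itself, and two tuples of further variable edges on the vertices of $C$:
\[
T=(e_1,\dots,e_r),\quad e_i=(s_i,X_i,t_i),\qquad H=\big((s_{f(i)},Z_i,t_i)\big)_{1\le i\le r}.
\]
It holds under $\sigma$ if $\sigma C\cup\sigma H\vdash\sigma e_i$ for all $i$.
\end{itemize}
The \emph{graph of a test} is $G$ or $C\cup T$. Its \emph{outputs} are $X$ or the $Z_i$. The \emph{size} of a system is its total number of variables, tests, vertices and variable edges. Letters and letter edges are not counted.
\end{definition}

A \emph{move} $(i,j)$ over $C$, with $i\ne j$, acts on an $r$-tuple of arcs. Suppose that entry $i$ is $(p,x,t_i)$, that entry $j$ is $(p',y,t_j)$, and that $w$ labels a possibly empty path of $\sigma C$ from $t_j$ to $p$. The move replaces entry $i$ by
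\[
(p',\,ywx,\,t_i).
\]
Each entry has a \emph{head}. At the start, entry $i$ has head $i$, and the move gives it the head of entry $j$. If we start from $\sigma T$ and entry $i$ has head $k$, then its source is $s_k$, and its word begins with $\sigma X_k$ and ends with $\sigma X_i$.

A \emph{history} of a rigid test is a sequence of moves from $\sigma T$ to $\sigma H$ whose final heads are given by $f$. By (F1), each tuple of a history, together with $\sigma C$, entails the previous one. So a test with a history holds. A \emph{traced solution} is a solution together with a history for each rigid test.

\begin{proposition}\label{prop:translate}
From a constraint one can compute finitely many systems over $A$ with two properties. If the constraint is satisfiable, one of them has a traced solution. If one of them has a solution, the constraint is satisfiable.
\end{proposition}
\begin{proof}
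Guess the empty variables and erase them. Removing the resulting $\varepsilon$-edges keeps restricted automata restricted. Name each nonempty word $U$ of the constraint by a new variable, tested by the automaton that is a line spelling $U$. Word equations and membership conditions are now positive or negative tests, or they concern the empty word and can be evaluated.

For a rigid equation, add a vertex for each hypothesis, with two arcs saying that it equals both sides. Add vertices $p^*,q^*$, with arcs saying that they equal the two sides of the conclusion. Contract the arcs with empty labels, and call the result $\Gamma_0$. By (F2), the rigid equation holds iff $p^*\equiv_{\Gamma_0}q^*$. By Lemma~\ref{lem:fold}, there is then a sequence
\[
\Gamma_0,\ \Gamma_0',\ \Gamma_1,\ \Gamma_1',\ \dots,\ \Gamma_m
\]
in which slides lead from $\Gamma_k$ to $\Gamma'_k$, one merge leads from $\Gamma'_k$ to $\Gamma_{k+1}$, and $p^*=q^*$ in $\Gamma_m$. Each merge deletes an arc, so $m$ is at most the number of arcs of $\Gamma_0$.

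Guess the underlying graphs and the merges, and use variables for the labels. Express the equality of labels in each merge by a positive test. Add the rigid tests with $C$ edgeless, $T=\Gamma_k'$ and $H=\Gamma_k$, guessing $f$. A slide read backwards is a move, so the right guesses give a traced solution. Conversely, take any solution. Interpret each merged vertex by any one of its original vertices. By induction on $k$, the arcs of $\Gamma_k$ and $\Gamma'_k$ and all identifications hold modulo $\equiv_{\Gamma_0}$. Hence $p^*\equiv_{\Gamma_0}q^*$.
\end{proof}

\subsection{A well quasi ordering on systems}

Let $\mathcal S_K$ be the class of systems of size at most $K$. Write $S\le S'$ if, up to renaming, $S$ is obtained from $S'$ by deleting some letters and their edges. The \emph{type} of a letter is the set of pairs of vertices that it joins. There are at most $2^{K^2}$ types.

A member of $\mathcal S_K$ is described by one of finitely many choices for everything except its letters, and by the number in $\N\cup\{\omega\}$ of letters of each type. It can thus be viewed as a configuration of a counter machine. By Dickson's lemma, $\le$ is a well quasi ordering on $\mathcal S_K$, so every increasing chain of upward closed sets stabilises.

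For $n\ge1$, let $\Sat_n\subseteq\mathcal S_K$ consist of the systems having a solution whose values all have length at most $n$.

\begin{lemma}\label{lem:letters}
A solution remains a solution when letters are added, so $\Sat_n$ is upward closed. A solution of $S\in\mathcal S_K$ that uses $m$ distinct letters solves a restriction of $S$ to at most $m+2^{K^2}$ letters.
\end{lemma}
\begin{proof}
Letters that occur in no value do not affect positive or negative tests, and adding edges preserves rigid tests. For the second claim, keep the letters used and one letter of each type. Send each deleted letter to a kept letter of the same type and apply (F2).
\end{proof}

\section{Accelerating one letter}\label{sec:accel}

Call a relation on integers \emph{definable} if we can compute for it an existential formula over $(\mathbb Z,0,1,+,\le,\mid)$. Bel'tyukov \cite{Bel} and Lipshitz \cite{Lip} proved that satisfiability of such formulae is decidable. Presburger relations and their complements are definable, by quantifier elimination.

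Consider a finite directed graph on $V$ whose weights are integer affine forms in some unknowns. For fixed values of the unknowns it is a one-counter system. Its configurations are the pairs in $V\times\N$, and an edge adds its weight to the counter, which must stay nonnegative. The next lemma is close to results of \cite{DMV,HKOW}. We include its short proof.

\begin{lemma}\label{lem:vass}
(a) The relation ``some path from $p$ to $q$ has total weight $z$'' is definable. It is Presburger if all edges on cycles have constant weights.

(b) If every edge has a reverse edge of opposite weight, then $(p,0)\xrightarrow{*}(q,0)$ is definable.
\end{lemma}
\begin{proof}
(a) Deleting simple cycles reduces any path to a path $\pi$ of length at most $|V|^2$ with the same ends and the same set of vertices. Conversely, simple cycles that meet $\pi$ can be inserted freely. So the relation is a finite disjunction, over $\pi$, of statements
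\[
z=\mathrm{wt}(\pi)+\sum_\gamma z_\gamma\quad\text{for some } z_\gamma\in\N\cdot\mathrm{wt}(\gamma),
\]
where $\gamma$ ranges over the simple cycles meeting $\pi$. The condition on $z_\gamma$ is a divisibility together with a condition on signs.

(b) Say that $p$ \emph{pumps} if some run from $(p,0)$ of at most $|V|$ steps visits a vertex with two different counter values. This is a Presburger condition. We claim that $(p,0)\xrightarrow{*}(q,0)$ iff either there is a run of fewer than $|V|$ steps, or $p$ and $q$ both pump and some path from $p$ to $q$ has weight $0$.

A shortest run repeats no configuration. If it has at least $|V|$ steps, its beginning shows that $p$ pumps, and its end, read backwards, shows that $q$ pumps.

Conversely, reachability is symmetric, and it is preserved by adding a positive constant to the counter. If $(p,0)$ reaches $(s,k)$ and $(s,k+d)$ with $d>0$, then it reaches $(p,d)$, hence every $(p,jd)$. Likewise $(q,0)$ reaches every $(q,jd')$ for some $d'>0$. For a large multiple $N$ of $dd'$, the path of weight $0$ is a run from $(p,N)$ to $(q,N)$.
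\end{proof}

\begin{proposition}\label{prop:oneletter}
There is a computable function $g_1$ with the following property. Let $S\in\mathcal S_K$ and let $a$ be a letter. If $S$ has a solution in which every value has at most $n$ occurrences of letters other than $a$, then $S\in\Sat_{g_1(K,n)}$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:letters} we may assume that $S$ has at most $Kn+1+2^{K^2}$ letters. Fix for each variable a pattern
\[
a^{y_0}c_1a^{y_1}\cdots c_ka^{y_k},\qquad k\le n,\quad c_j\ne a,
\]
with unknown exponents. Up to renaming there are finitely many choices of system and patterns. We show that, for each choice, the exponents that give a solution form a definable set. We can then decide which of these sets are nonempty, find one element in each, and let $g_1(K,n)$ bound the resulting lengths.

Replace each variable edge by a line that follows its pattern. A factor $a^y$ becomes one \emph{$a$-edge} of weight $y$. The original edges labelled $a$ are $a$-edges of weight $1$.

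For a positive test, choose the edges that read the letters $c_j$ of its output. They must be joined to each other, and to $I$ and $F$, by paths of $a$-edges with prescribed weights. This is definable by Lemma~\ref{lem:vass}(a). In a restricted automaton no unknown weight lies on a cycle. Acceptance is then Presburger, so negative tests are definable too.

For a rigid test and an index $i$, add to $C\cup H$ a line spelling $X_i$ from $s_i$ to a new vertex. We must express that this vertex is equivalent to $t_i$. We use congruence closure \cite{NO}.

Given a set $E$ of pairs of vertices, form a one-counter system in which $(p,k)$ stands for $p\cdot a^k$. An $a$-edge of weight $y$ from $p$ to $q$ gives a transition from $p$ to $q$ of weight $-y$, and its reverse. A pair in $E$ gives transitions of weight $0$ in both directions. Write $p\approx_Eq$ for $(p,0)\xrightarrow{*}(q,0)$. Start from $E=\emptyset$, and add $(q,q')$ whenever there are edges $(p,c,q)$ and $(p',c,q')$ with $c\ne a$ and $p\approx_Ep'$. At every stage $p\approx_Eq$ implies $p\equiv q$.

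When nothing more can be added, the converse holds. Indeed, let the letters act on the classes of mutually reachable configurations, together with a sink. The letter $a$ increments the counter. A letter $c\neq a$ sends the class of $(p,0)$ to that of $(q,0)$ for each edge $(p,c,q)$, and sends all other classes to the sink. These actions are well defined and satisfy every arc. So equivalent vertices lie in the same class.

There are finitely many possible sequences of additions. Hence $p\equiv q$ is a finite disjunction of conjunctions of statements $p'\approx_Eq'$, and Lemma~\ref{lem:vass}(b) applies.
\end{proof}

\section{Compression of systems}\label{sec:comp}

This section proves the following statement. The sequence in it depends on the traced solution, and the algorithm will never construct it.

\begin{proposition}\label{prop:chain}
From a system $S_0$ over a finite alphabet one can compute a number $K$ and a program for a total function $g$, with $g(n)\ge n$, such that the following holds. If $S_0$ has a traced solution, there are systems $S_0,\dots,S_m$, the last without variables or tests, satisfying two conditions:
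\begin{itemize}
\item[(1)] every $S_i$ belongs to $\mathcal S_K$;
\item[(2)] for all $i<m$ and $n\ge1$, if $S_{i+1}\in\Sat_n$ then $S_i\in\Sat_{g(n)}$.
\end{itemize}
\end{proposition}

\subsection{One compression}

Fix a system $S$ over $A$, a traced solution $\sigma$, and a set $L\subseteq A$. Put $R=A\setminus L$. A word is \emph{long} if it has at least two occurrences of letters of $L$, and \emph{short} otherwise. A variable is long or short according to its value.

A \emph{left compression} cuts words before each letter of $L$. Its new alphabet is the set $B=LR^*$ of \emph{blocks}. The morphism $h:B^*\to A^*$ that spells out the blocks is injective. A long word $x$ has a unique factorisation
\[
x=u\,h(\mu(x))\,v,\qquad u\in R^*,\quad \mu(x)\in B^+,\quad v\in LR^*.
\]
A \emph{right compression} is the mirror image: $B=R^*L$, $u\in R^*L$ and $v\in R^*$. In both cases $\mu(x)$ is shorter than $x$. Moreover, if $x$ is a long factor of $y$, then $y$ is long and $\mu(x)$ is a factor of $\mu(y)$. We write $u_X,v_X$ for the outer parts of $\sigma X$.

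A rigid test is \emph{ready} if all its $X_i$ are long or all its $Z_i$ are short. Assume for now that all rigid tests are ready.

\paragraph{Construction of the compressed system $S'$:}
Let $G$ be the graph of a test. Replace each edge labelled by a short variable $X$ by a line spelling $\sigma X$. Replace each edge labelled by a long variable $X$ by a line spelling $u_XXv_X$. Call the result $\widehat G$.

A vertex of $\widehat G$ is \emph{kept} if it has an outgoing edge labelled by a variable or by a letter of $L$. For a right compression, use incoming edges instead. Both ends of each variable edge are kept. The graph $G'$ has the kept vertices and the variable edges of $\widehat G$. It also has an edge $(p,b,q)$ whenever the block $b$ labels a path of letter edges of $\widehat G$ between kept vertices $p$ and $q$.

The system $S'$ has alphabet $B$, the long variables, and the following tests.
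\begin{itemize}
\item A test whose outputs are all short is dropped.
\item A positive or negative test with a long output $X$ gets the automaton $(G',I',F')$. Here $I'$ consists of the kept vertices reached from $I$ by letter edges spelling $u_X$. The set $F'$ consists of the kept vertices from which letter edges spelling $v_X$ lead to $F$.
\item A rigid test whose $X_i$ are all long becomes $(C',T',H')$. Here $T'$ consists of the edges $(s'_i,X_i,t'_i)$ of $G'$ that come from $T$, the graph $C'$ is the rest of $G'$, and $H'$ consists of the edges $(s'_{f(i)},Z_i,t'_i)$.
\end{itemize}
A cycle of $G'$ through a variable edge gives one in $G$, so restricted automata stay restricted. In the third case, the history shows that $Z_i$ is long and that
\begin{equation}\tag{$*$}
u_{Z_i}=u_{X_{f(i)}},\qquad v_{Z_i}=v_{X_i}.
\end{equation}

\begin{lemma}\label{lem:compress}
(a) The assignment $X\mapsto\mu(\sigma X)$ is a traced solution of $S'$. Its histories use the same sequences of pairs $(i,j)$ as before.

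(b) Let $\tau'$ be any solution of $S'$. Put $\tau X=u_Xh(\tau'X)v_X$ for long $X$, and $\tau X=\sigma X$ for short $X$. Then $\tau$ is a solution of $S$.
\end{lemma}
\begin{proof}
Let $\tau'$ first be any assignment for $S'$, and define $\tau$ as in (b). In $\widehat G$, give a long variable $Y$ the value $h(\tau'Y)$. We discuss paths for a left compression; the other case is symmetric.

\emph{Paths.} Let $p,q$ be kept and $z\in B^*$. A path of $G'$ from $p$ to $q$ labelled $z$ gives a path of $\widehat G$ labelled $h(z)$. The converse also holds. Indeed, the word on an edge labelled $Y$ begins with a letter of $L$. The next let\-ter on the path, if any, is the first letter of $v_Y$, which is also in $L$. So this edge reads whole blocks of $z$, and these spell $\tau'Y$. All other boundaries between blocks fall on kept vertices. The two paths use the same variable edges.

\emph{Positive and negative tests.} Let the output $X$ be long, and take a path of $\widehat G$ from $I$ to $F$ labelled $u_Xh(\tau'X)v_X$. The prefix $u_X$ has no letter of $L$, so it is read by letter edges, and it leads to a kept vertex. Before reaching $F$, the path must follow every edge labelled $Y$ by the line $v_Y$. Hence the last letter of $L$ on the path is read by a letter edge. So $v_X$ is read by letter edges, from a kept vertex. With the previous paragraph, this shows that the old automaton accepts $\tau X$ iff the new one accepts $\tau'X$.

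\emph{Dropped tests.} Long variables have long values under both $\sigma$ and $\tau$, so a path with a short label uses none of their edges. A dropped positive or negative test is therefore still true under $\tau$. In a dropped rigid test, all words of the history are factors of the outputs, hence short. The same history is valid under $\tau$.

\emph{Rigid tests, part (a).} Replace entry $i$, with head $k$ and word $x$, by $(s'_k,\mu(x),t'_i)$. Suppose that a move $(i,j)$ changes $x$ into $ywx$. Then
\[
\mu(ywx)=\mu(y)\,z\,\mu(x),\qquad h(z)=v_{X_j}\,w\,u_{X_k}.
\]
The word $h(z)$ labels a path of $\widehat G$ from $t'_j$ to $s'_k$ that avoids the edges of $T'$. So $z$ labels a path of $C'$, and we obtain a move over $C'$.

\emph{Rigid tests, part (b).} This argument covers both directions of compression. We interpret the vertices of $\widehat G$ by terms, and work modulo $\equiv_{\tau C\cup\tau H}$. Put $\iota(p)=p$ for old vertices.
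\begin{itemize}
\item Consider a new vertex on a line that replaces an edge of $C$, or on the part $u_{X_i}$ of the line of $e_i$. If the line starts at $p$ and reaches this vertex after reading $y$, interpret the vertex by $p\cdot y$.
\item Consider a new vertex on the part $v_{X_i}$ of the line of $e_i$, reached from $t'_i$ by reading $y$. Interpret it by $s_{f(i)}\cdot u_{Z_i}h(\tau'Z_i)y$.
\end{itemize}
By $(*)$, every edge of $\widehat G$ outside $T'$, and every edge of $H'$, becomes either an identity or an arc of $\tau C\cup\tau H$. So all edges of $C'\cup H'$ hold. Since $\tau'$ is a solution, (F2) gives $s_i\cdot u_{X_i}h(\tau'X_i)\equiv\iota(t'_i)$. Appending $v_{X_i}$ gives $s_i\cdot\tau X_i\equiv t_i$.
\end{proof}

\subsection{Making the rigid tests ready}

Let $(C,T,H)$ be a rigid test that is not ready. Its width $r$ is at least $2$, because a history of width $1$ has no moves.

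A segment of the history is \emph{reducible} if there is a nonempty proper set $J$ of indices such that each of its moves $(i,j)$ with $i\in J$ has $j\in J$. A segment with at most one move is reducible. A \emph{stretch} is a shortest irreducible segment starting at a given tuple. It consists of two reducible segments, the second being its last move.

\begin{lemma}\label{lem:mix}
After $r-1$ consecutive stretches, every word of the final tuple contains every word of the starting tuple as a factor.
\end{lemma}
\begin{proof}
Fix a starting word. The set of entries that contain it is nonempty and never shrinks. If it is not full, it grows during the next stretch, since otherwise its complement would make that stretch reducible.
\end{proof}

A similar grouping of moves is used to accelerate Rauzy induction \cite{MMY}.

\paragraph{Construction of an advance:}
Cut the history into four consecutive parts:
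\begin{itemize}
\item[(i)] the longest initial part in which all words are short, omitted if some $X_i$ is long;
\item[(ii)] the next move;
\item[(iii)] the next $r-1$ stretches;
\item[(iv)] the rest, possibly without moves.
\end{itemize}
The history may end before (ii) or (iii) is complete. In that case the unfinished part, possibly without moves, is a reducible segment ending in $H$, and there is no part (iv). In all cases, (ii) and (iii) consist of at most $2r-1$ reducible segments.

Introduce new variables for the words of the tuples at all these cuts. Each segment, from a tuple $P$ to a tuple $Q$, is a history of the rigid test $(C,P,Q)$, with heads counted from $P$. Together these tests imply the original one. The test for (i) is ready. There is a long word after (ii), so the test for (iv) is ready by Lemma~\ref{lem:mix}.

It remains to treat a reducible segment $(C,P,Q)$. Let $J$ be as in the definition, and let $\bar J$ be its complement. Put $C_1=C\cup P_J$. Throughout the segment, the following two statements hold.
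\begin{itemize}
\item The word of an entry in $J$ labels a path of $C_1$ between the ends of that entry.
\item An entry $i\in\bar J$ has a word $w_im_i$, where $w_i$ labels a path of $C_1$ from its source to some vertex $p_i$. The tuple $(p_i,m_i,t_i)_{i\in\bar J}$ is obtained from $P_{\bar J}$ by moves over $C_1$.
\end{itemize}
The first follows from the choice of $J$. For the second, all $w_i$ are empty at the start. Consider a move $(i,j)$ with $i\in\bar J$ and connecting word $w$. If $j\in J$ and entry $j$ has word $y$, replace $w_i$ by $yww_i$. If $j\in\bar J$, replace $w_i$, $p_i$, $m_i$ by $w_j$, $p_j$, $m_j(ww_i)m_i$. This is a move over $C_1$.

Let $M=(p_i,Y_i,t_i)_{i\in\bar J}$ be the last of these tuples, with new variables $Y_i$ for the words $m_i$. Replace $(C,P,Q)$ by:
\begin{itemize}
\item the rigid tests $(C,P_J,Q_J)$ and $(C_1,P_{\bar J},M)$;
\item for each $i\in\bar J$, a positive test on the variable of $Q_i$. Its graph is $C_1$ together with an edge labelled $Y_i$ from $p_i$ to a new sink. The source of $Q_i$ is initial and the sink is final.
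\end{itemize}
These tests hold, and the two rigid ones have histories. They also imply $(C,P,Q)$ under any assignment. Indeed, the first rigid test gives $P_J$, hence all of $C_1$, from $C\cup Q$. The positive tests and (F1) then give $M$. The second rigid test gives $P_{\bar J}$.

This completes the \emph{advance}. Each new test receives its own copy of the vertices. We regard the test for (iv) as the old test continuing, and all other new tests as its \emph{children}. There are at most $2r(r+1)$ children, and those that are not ready have smaller width. We advance these in turn, until all rigid tests are ready. We call the whole process \emph{preparation}. We have shown the following.

\begin{lemma}\label{lem:prepare}
The prepared system has a traced solution extending $\sigma$, and each of its solutions solves $S$. Every new value is a factor of an old value. It also begins with an old value and ends with an old value.
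\end{lemma}

\subsection{Margins}

Each compression creates vertices next to the variable edges. To count them, we attach two sets of vertices, called \emph{margins}, to each variable edge $e$ in the graph of a test. All margins are pairwise disjoint, and they satisfy:
\begin{itemize}
\item[(M1)] A vertex of $\In(e)$ is not the target of a variable edge. It has at most one outgoing edge, which is $e$ or a letter edge into $\In(e)$.
\item[(M2)] A vertex of $\Out(e)$ is not the source of a variable edge. It has at most one incoming edge, which is $e$ or a letter edge from $\Out(e)$.
\end{itemize}
The other vertices form the \emph{core}. In $S_0$ all margins are empty.

\paragraph{Margins in a compression:}
Let $e$ be labelled by a long variable $X$. Add the new vertices of the line $u_X$ to $\In(e)$, and those of the line $v_X$ to $\Out(e)$. Then restrict to kept vertices. Each margin gains at most one vertex. If $X$ is short, the kept vertices of its margins join the core, and so does at most one new vertex of the line $\sigma X$.

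Condition (M1) clearly holds in $\widehat G$. The letter paths from a vertex of $\In(e)$ are therefore prefixes of a single path, which stays in $\In(e)$. For a right compression no block is a proper prefix of another, so at most one of these paths gives an edge of $G'$. For a left compression, suppose that two of them spell blocks. The shorter one ends at a vertex whose only outgoing label is in $R$, and this vertex is not kept. So (M1) holds in $G'$, and (M2) follows by symmetry.

\paragraph{Margins in an advance:}
We adjust each test produced by an advance of $(C,T,H)$, before it is advanced further. Its graph consists of $C$, at most $r$ new variable edges, and possibly a sink. Each new edge has a head $k$ counted from $T$: it starts at $s_k$, and its word begins with $\sigma X_k$. The new edges have distinct indices $i$. The word of the edge with index $i$ ends with $\sigma X_i$, and the edge ends at $t_i$ or at the sink.
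\begin{itemize}
\item Replace $\In(e_k)$ by one copy for each new edge with head $k$, copying its internal and incoming edges too. That copy becomes the set $\In$ of the new edge. If $s_k\in\In(e_k)$, the new edge starts from its own copy of $s_k$.
\item Give $\Out(e_i)$ to the new edge with index $i$, if there is one and it ends at $t_i$. Otherwise delete $\Out(e_i)$.
\end{itemize}
The margins of the edges of $C$ are unchanged. Conditions (M1) and (M2) now hold in the new graph.

Lemma~\ref{lem:prepare} remains true after this adjustment. All paths used in the construction of the advance alternate between new edges and paths of $C$. Each such path of $C$ leads from the target $t_j$ of a new edge to the source $s_k$ of a specified new edge. By (M2), it meets $\Out(e_i)$ only if $i=j$. By (M1), it meets $\In(e_l)$ only if $l=k$, and it then stays there. So it lifts to the required copy. In a positive test, we take the start of the lifted path as initial vertex. Conversely, forgetting the copies maps edges to edges with the same labels. Hence the adjusted test implies the unadjusted one, by (F2) in the rigid case.

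\subsection{The two conditions}

\paragraph{Construction of the sequence:}
Suppose that $S_i$ has a traced solution and at least one variable. Let $D$ be the set of first and last letters of the values. A \emph{candidate} is a left or right compression for which
\[
L=D\qquad\text{or}\qquad R=\{a\}\ \text{ for some }a\in D .
\]
A \emph{step} chooses a candidate, prepares $S_i$ for it, compresses, and deletes the variables that occur in no test. This gives $S_{i+1}$ and a traced solution of it. The choice is specified in Lemma~\ref{lem:size}. The maximal length of a value strictly decreases at each step. So the sequence ends with a system without variables, and hence without tests.

From now on, $r\ge1$ bounds the widths in $S_0$.

\begin{lemma}\label{lem:tests}
One can compute $K_1\geq 1$ such that, for any choices of candidates, all systems of the sequence have at most $K_1$ tests, variables and variable edges, both before and after preparation.
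\end{lemma}
\begin{proof}
Follow a word through the later steps by applying $\mu$ repeatedly. Say that it \emph{expires} at the first step at which it is short. A factor of a word expires no later than that word.

A test survives a step only if all its outputs are long. The outputs of a child are factors of outputs of its parent. So a test and all its descendants are gone once all its outputs have expired.

Fix a rigid test. Let $T^k$ be its tuple $T$ after its $k$th advance, if it still exists. The children made by this advance have outputs that are factors of words of $T^k$. Suppose that advance $k+2$ takes place. Then some word of $T^{k+1}$ expires in that step. By Lemma~\ref{lem:mix}, this word contained all words of $T^k$ when it was introduced. So all children of advance $k$, and all their descendants, are gone by the end of that step.

Hence, at any moment, at most three advances of a given test have a child or later descendant still present. The present tests and their ancestors therefore form a forest with branching at most $6r(r+1)$. Its roots are tests of $S_0$. Its depth is at most $r$, because a child that is advanced has smaller width than its parent. This bounds the number of tests.

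Neither an advance nor a compression increases the number of variable edges in the graph of a test. Each test also has at most $r$ outputs. This gives the other bounds.
\end{proof}

\begin{lemma}\label{lem:size}
The candidates can be chosen so that condition (1) holds for a computable $K$, which also bounds the sizes of the prepared systems.
\end{lemma}
\begin{proof}
An advance copies margins, so we weight them in such a way that the extra copies count for little.

\emph{Ranks.} When a rigid test first appears, rank the entries of each tuple of its history by $1,2,\dots$, working backwards. The last tuple is ranked arbitrarily. A move $(i,j)$ defines a map $\varphi$ with $\varphi(i)=j$ and $\varphi(k)=k$ for $k\neq i$. List the indices in order of their rank after the move, and apply $\varphi$ to the list. Keep only first occurrences, and append $i$. This gives the ranking before the move.

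By induction, the rank of an entry is at least the rank of its head in any earlier tuple. The rankings are retained under compression, and also when a test continues after an advance. (This ordering resembles the lookdown construction of \cite{DK}.)

\emph{Weights.} Consider a test at depth $d$ in the forest above. If $e_k$ belongs to its tuple $T$ and has rank $\rho$, give $\In(e_k)$ the \emph{level} $(r+1)d+\rho$. Give all other margins of the test the level $(r+1)d$. All levels are less than $(r+1)^2$. Put
\[
\delta=\frac1{4K_1+2},\qquad\lambda=\frac{K_1}{\delta}.
\]
A vertex in a margin of level $\ell$ has weight $\lambda^{-\ell}$. Let $\Phi_i$ be the total weight in $S_i$, so that $\Phi_0=0$.

After preparation, a margin of level $\ell$ has at most $K_1$ copies. At most one has level $\ell$, and all others have a larger level. Indeed, copies in descendants lie at a greater depth. Within the continuing test only the sets $\In(e_k)$ are duplicated, and their copies have distinct ranks, none smaller than before. So preparation multiplies the weight of each vertex, summed over its copies, by at most $1+K_1/\lambda=1+\delta$.

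\emph{The choice.} For a vertex of some $\In(e)$, look at the first letter of the word on its outgoing edge.

\textbf{Case 1:} This letter is some $a\in D$. Assign the vertex to the left compression with $R=\{a\}$.

\textbf{Case 2:} This letter is not in $D$, or there is no outgoing edge. Assign the vertex to the left compression with $L=D$.

Every copy of the vertex has the same first letter, or no outgoing edge. So the assigned compression keeps none of the copies. In the same way, assign the vertices of the sets $\Out(e)$ to right compressions, using the last letter on the incoming edge.

There are at most $4K_1+2$ candidates. Choose one whose assigned vertices weigh at least $\delta\Phi_i$. Compression adds at most $2K_1$ vertices to the margins, each of weight at most $1$. Hence
\[
\Phi_{i+1}\le(1+\delta)(1-\delta)\Phi_i+2K_1,
\]
and so $\Phi_i\le2K_1/\delta^2$ for all $i$. Before or after preparation, the margins therefore contain at most
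\[
K_2=4K_1\delta^{-2}\lambda^{(r+1)^2}
\]
vertices in total.

\emph{The core.} Follow a test and its ancestors from $S_0$ onwards. Apart from at most one sink, their core grows only when a compression removes a variable edge. It then grows by at most $K_2+1$ vertices per edge. The number of variable edges in their graphs never increases, so at most $K_1$ edges are removed in this way. This bounds the core of every test. Together with Lemma~\ref{lem:tests}, it bounds the size.
\end{proof}

\begin{lemma}\label{lem:growth}
Condition (2) holds for a function $g$ computable from $K$.
\end{lemma}
\begin{proof}
Let $\tau'$ solve $S_{i+1}$ with values of length at most $n$. Give arbitrary values of length one to the long variables that were deleted as unused. By Lemmas~\ref{lem:compress}(b) and~\ref{lem:prepare}, any such solution yields a solution $\tau$ of $S_i$.

\textbf{Case 1: $R=\{a\}$.} Every value of $\tau$ has at most $n+1$ occurrences of letters other than $a$. By Proposition~\ref{prop:oneletter}, $S_i\in\Sat_{g_1(K,n+1)}$.

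\textbf{Case 2: $L=D$.} By Lemma~\ref{lem:prepare}, all values of the traced solution of the prepared system begin and end with letters of $L$. So short values have length one, and $|u_Xv_X|=1$ for long $X$. It suffices to make the blocks used by $\tau'$ short enough.

The graphs $\widehat G$ have at most $2K$ vertices in total. The type of a block is determined by the relation that it induces on these vertices. So the blocks of a given type form a language accepted by a deterministic automaton with $\kappa=2^{4K^2}+2$ states.

Put $N=Kn+2^{K^2}$. By pumping, such a language either has only words of length less than $\kappa$, or has at least $N$ words of length at most $\kappa(N+1)$. By Lemma~\ref{lem:letters}, $\tau'$ solves a restriction of $S_{i+1}$ to at most $N$ blocks. Replace these blocks, injectively, by blocks of the same types and of length at most $\kappa(N+1)$. This only renames letters, so it gives another solution of $S_{i+1}$. The corresponding solution of $S_i$ has values of length at most $n\kappa(N+1)+1$.

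Let $g(n)$ be the larger of the two bounds.
\end{proof}

Lemmas~\ref{lem:size} and~\ref{lem:growth} prove Proposition~\ref{prop:chain}.

\section{Decidability results}\label{sec:dec}

The following algorithm takes a system $S_0$ over a finite alphabet.

\begin{quote}
\textbf{Algorithm} \textsc{Bound}$(S_0)$
\begin{enumerate}
\item Compute $K$ and $g$ from Proposition~\ref{prop:chain}, and set $n:=1$.
\item List, up to renaming, the systems of $\mathcal S_K$ with at most $Kg(n)+2^{K^2}$ letters.
\item If one of them lies in $\Sat_{g(n)}\setminus\Sat_n$, set $n:=g(n)$ and go to line 2.
\item Return $n$.
\end{enumerate}
\end{quote}

Line 3 is a finite search, since a given assignment can be checked.

\begin{proposition}\label{prop:bound}
Algorithm \textsc{Bound} terminates. If $S_0$ has a traced solution, then $S_0\in\Sat_n$ for the number $n$ returned.
\end{proposition}
\begin{proof}
Each return to line 2 strictly enlarges the upward closed set $\Sat_n$. Since $\mathcal S_K$ is well quasi ordered, this happens finitely often.

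At the end, $\Sat_{g(n)}=\Sat_n$. Indeed, by Lemma~\ref{lem:letters}, any $S\in\Sat_{g(n)}$ has a restriction that lies in $\Sat_{g(n)}$ and is listed in line 2. That restriction lies in $\Sat_n$, and hence so does $S$.

Take the sequence of Proposition~\ref{prop:chain}. Its last system lies in $\Sat_n$. By condition (2), $S_{i+1}\in\Sat_n$ implies $S_i\in\Sat_{g(n)}=\Sat_n$. So $S_0\in\Sat_n$.
\end{proof}

\begin{theorem}\label{thm:main}
Satisfiability of constraints is decidable.
\end{theorem}
\begin{proof}
For each system given by Proposition~\ref{prop:translate}, run \textsc{Bound} and try all assignments whose values have at most the returned length. If the constraint is satisfiable, one of the systems has a traced solution, and the search succeeds by Proposition~\ref{prop:bound}. If the search succeeds, the constraint is satisfiable by Proposition~\ref{prop:translate}.
\end{proof}

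\begin{corollary}\label{cor:sreu}
Monadic simultaneous rigid $E$-unification is decidable.
\end{corollary}
\begin{proof}
Write a ground term $f_k(\cdots f_1(c)\cdots)$ as $c\cdot f_1\cdots f_k$. For each variable $x$, guess the constant $c$ in its value and replace $x$ by $c\cdot X$, where $X$ is a word variable. Each of the finitely many guesses gives a constraint.
\end{proof}

\begin{corollary}
Take a finite signature with at least one constant, function symbols of arity at most one, and arbitrary predicate symbols. It is decidable whether a quantifier-free formula with equality has a valid ground instance.
\end{corollary}
\begin{proof}
Put the formula in conjunctive normal form. A ground clause is valid iff one of its positive literals is true in the initial model of its negated atoms. Let $E$ be the set of its negated equations. The condition says that $E$ implies a positive equation, or that $E$ equates the arguments of a positive atom with those of a negated atom with the same predicate. Guessing these literals in each clause gives an instance of monadic SREU.
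\end{proof}

Applied to a disjunction of $m$ renamed copies of a formula, this decides whether a Herbrand disjunction of given length $m$ exists.

\begin{corollary}\label{cor:factor}
The existential theory of $A^*$ with concatenation, constants, regular predicates and the factor relation is decidable. Negation is allowed on all atoms.
\end{corollary}
\begin{proof}
Use disjunctive normal form. Each atom has the form $U\in\mathcal A$ for a restricted automaton. For $U=W$, take a line spelling $W$. For ``$W$ is a factor of $U$'', add loops for all letters at both ends of that line.
\end{proof}

The restriction on negated automata cannot be removed. The reason is an elementary fact about the Frobenius number.

\begin{proposition}\label{prop:undec}
Over a one-letter alphabet, satisfiability of word equations with conditions $X\in Y^*$ and $X\notin Y^*Z^*$ is undecidable.
\end{proposition}
\begin{proof}
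Identify $a^n$ with $n$. We can express addition, constants and divisibility. For $k\ge2$, the largest integer outside $k\N+(k+1)\N$ is $k^2-k-1$. Consider the conditions
\[
k\mid n+1,\qquad k+1\mid n+k,\qquad n\notin k\N+(k+1)\N.
\]
They hold for $n=k^2-k-1$. The first two determine $n$ modulo $k(k+1)$, and the third gives $n<k(k+1)$. So this is their only solution in $\N$. Taking $k=x+2$, we can define $x^2$, and hence multiplication. The result follows from the undecidability of polynomial equations over $\N$ \cite{Mat}.
\end{proof}

\section{Conclusion and perspective}

Simultaneous rigid $E$-unification is decidable for monadic signatures, also in combination with word equations, automata with variables, and negated factor constraints.

The proof gives no useful complexity bound, since it relies on Dickson's lemma and on an exhaustive search. The complexity of monadic SREU thus remains open. We also leave two extensions unresolved. One is monadic simultaneous rigid \emph{reachability} \cite{CGJV}, where the hypotheses are oriented rules. The other is equations in free groups with conditions $X\in\langle Y_1,\dots,Y_k\rangle$ on unknown generators. In both cases Lemma~\ref{lem:fold} would need a replacement.

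\end{document}
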